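\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\dist}{\operatorname{d}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}

\begin{document}

\title[Spectral gap and scalar curvature on Cartan-Hadamard three-manifolds]{Spectral gap and scalar curvature \\ on Cartan-Hadamard three-manifolds \\ and some results on volume entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 58J50. Secondary: 46E35, 53C20, 53C21.}
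\keywords{Cartan-Hadamard manifolds; scalar curvature; spectral gap; Cheeger constant; Sobolev inequality; volume entropy.}

\begin{abstract}
We determine, in terms of curvature, which three-dimensional Cartan-Hadamard manifolds have a spectral gap. This happens \emph{if and only if} the total scalar curvature of the balls of some fixed radius is bounded away from zero. More precisely, the Cheeger constant and the square root of the bottom of the spectrum are comparable, up to absolute constants, to one explicit curvature quantity. No lower curvature bound is assumed. In particular, McKean's theorem holds in dimension three under a negative upper bound on the \emph{scalar} curvature. We also consider the opposite bound $\Scal\ge-6$. Under it, the volume entropy is always less than $2.07$, but it can exceed the hyperbolic value $2$, even when the sectional curvatures are arbitrarily close to $-1$. The latter examples are not cocompact.
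\end{abstract}

\maketitle

\section{Introduction}

A complete, simply connected Riemannian manifold $M$ with nonpositive sectional curvatures is called a \emph{Cartan-Hadamard} manifold. Its \emph{bottom of the spectrum} and its \emph{Cheeger constant} are
\[
\lambda_0(M):=\inf_{f\in C^1_c(M)\setminus\{0\}}\frac{\|\nabla f\|_2^2}{\|f\|_2^2}\,,\qquad h(M):=\inf_{\Omega}\frac{|\partial\Omega|}{|\Omega|}\,,
\]
where $\Omega$ ranges over bounded open sets with smooth boundary. One always has $h\le2\sqrt{\lambda_0}$, see \cite{Ch}. Both numbers vanish on Euclidean space. By the theorems of McKean \cite{McK} and Yau \cite{Y}, both are positive if $\Sect\le-k<0$. On a Cartan-Hadamard manifold it is in fact enough that $\Ric\le-k<0$, see e.g.~\cite{Se}.

The problem of finding geometric conditions for a \emph{spectral gap}, that is for $\lambda_0>0$, is singled out by Schoen and Yau in \cite[Chapter III]{SY}. The conditions above are far from necessary. They also share one mechanism: they force the Laplacian of a distance function $r$ to be bounded below by a positive constant. This mechanism breaks down for the scalar curvature. On $\mathbb{H}^2\times\R$ we have $\Scal=-2$, and yet $\Delta r=2/r$ along the vertical geodesic. So one is led to ask: does negative \emph{scalar} curvature produce a spectral gap, and how much of it is needed?

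\vspace{0.1cm}
We answer this question completely in dimension three. Set
\begin{equation}\label{def-gamma}
m(R):=\inf_{x\in M}\int_{B_R(x)}|\Scal|\,dV\,,\qquad \gamma(M):=\sup_{R>0}\,\min\left\{\frac{m(R)}{R^2}\,,\,\frac1R\right\}.
\end{equation}
Roughly, $1/\gamma$ is the largest radius at which $M$ contains a ball with small scale-invariant total curvature. Theorem \ref{thm-main} states that $h$ and $\sqrt{\lambda_0}$ are comparable to $\gamma$, with absolute constants. Hence there is a gap exactly when $m(R)>0$ for some $R$. This condition allows $M$ to be flat on most of its volume, and to have curvature unbounded below. The same condition decides the validity of every subcritical Sobolev-type inequality (Corollary \ref{cor-sob}).

The proof cuts a domain into slices by the geodesic spheres about a distant point. The Riccati and Gauss equations split the scalar curvature into a \emph{radial} part, which is the second derivative of the area element, and a \emph{tangential} part, which is the Gauss curvature of the spheres. We control the first by convexity along rays, and the second by inner parallel curves inside each sphere. The difficulty is topological: a slice may have many holes, and each costs $2\pi$ in the Gauss-Bonnet formula. We show that holes with short boundary can be filled cheaply after the slice is moved a bounded distance towards the centre.

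\vspace{0.1cm}
The same splitting is informative under a \emph{lower} bound on the scalar curvature. Agol, Storm and Thurston \cite[Conjecture 12.2]{AST} conjectured that a closed three-manifold with $\Scal\ge-6$ has volume entropy at most $2$. Kazaras, Song and Xu \cite{KSX} showed that the entropy can instead be arbitrarily large. They record a question of B.~Lowe: does the conjecture hold for \emph{negatively curved} metrics? For these, Bishop's inequality gives the bound $\sqrt6\approx2.449$. We lower it to $2.066$ on every Cartan-Hadamard three-manifold (Theorem \ref{thm-ent}), and we prove that in this class the bound $2$ is false (Theorem \ref{thm-ex}). We do not settle Lowe's question for closed manifolds.

\vspace{0.1cm}
\emph{Linear isoperimetric inequalities and spectral gap}. The closest results to Theorem \ref{thm-main} that we know come from metric geometry. Peteranderl \cite{P} proved linear filling inequalities at and above the asymptotic rank in Hadamard spaces of finite asymptotic Nagata dimension. Papasoglu and Swenson \cite{PS}, who also exploit the two-dimensionality of metric spheres, bounded this dimension for CAT(0) three-manifolds. They deduced a linear inequality when the asymptotic rank is at most two \cite[Corollary 4.5]{PS}. For general CAT(0) spaces such inequalities fail \cite{St}. These criteria are stated in terms of the asymptotic rank and do not involve the curvature tensor. Our proof is independent of them, and it computes $h$ and $\lambda_0$ up to absolute factors. In the other direction, Muratori and Roncoroni \cite[Theorem 2.3]{MR} proved that the subcritical Sobolev-type inequalities fail if $\Ric\to0$ at infinity. We use their test functions, with an integral hypothesis on a single ball in place of pointwise decay.

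\vspace{0.1cm}
\emph{Scalar curvature in dimension three}. Applying Gauss-Bonnet to whole geodesic spheres is a classical device, see \cite{EO} and \cite[Section 4.2]{Ca}. What is new here is its localization to arbitrary domains. The method of parallel curves is due to Fiala \cite{F} and Hartman \cite{H}. Sharp \emph{upper} bounds on $\lambda_0$ under $\Scal\ge-6$ were obtained by Davaux \cite{D} and by Munteanu and Wang \cite{MW}. According to \cite{KSX}, an unpublished note of Agol proves that the entropy is at most $2$ if the universal cover has no cut locus and the two lowest Ricci eigenvalues sum to at least $-4$.

\subsection{Plan of the paper}
The results are stated and discussed in Section \ref{sec-stat}. Section \ref{sec-prel} collects the tools on geodesic spheres and parallel curves. Theorem \ref{thm-main} and its consequences are proved in Section \ref{sec-gap}. Section \ref{sec-ent} deals with volume entropy.

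\section{Statements of the main results}\label{sec-stat}

\subsection{Basic notations}
Throughout, $M$ is a smooth three-dimensional Cartan-Hadamard manifold, $dV$ is its volume measure and $\|\cdot\|_p$ is the $L^p(M)$ norm. We write $|\cdot|$ for volume or area, and put
\[
s:=-\tfrac12\,\Scal\ge0\,.
\]
The \emph{volume entropy} is $\ent(M):=\limsup_{R\to\infty}R^{-1}\log|B_R(x)|$, which does not depend on $x$. For $p\in[2,6]$ we let $C_p(M)\in(0,\infty]$ be the best constant in
\begin{equation}\label{sob}
\|f\|_p\le C_p(M)\,\|\nabla f\|_2\qquad\forall f\in C^1_c(M)\,.
\end{equation}

\subsection{The results}
The spectral gap is governed by the quantity $\gamma$ in \eqref{def-gamma}.

\begin{theorem}\label{thm-main}
Every three-dimensional Cartan-Hadamard manifold satisfies
\begin{equation}\label{main}
\frac{\gamma(M)}{300}\le h(M)\le2\sqrt{\lambda_0(M)}\le7\,\gamma(M)\,.
\end{equation}
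In particular, $\lambda_0(M)>0$ if and only if $h(M)>0$, if and only if there is $R>0$ such that
\begin{equation}\label{cond}
\inf_{x\in M}\int_{B_R(x)}|\Scal|\,dV>0\,.
\end{equation}
\end{theorem}

Under a pointwise bound the constant is better, and we obtain the scalar curvature version of McKean's theorem.

\begin{theorem}\label{thm-mck}
If $\Scal\le-2k$ on $M$ for some $k>0$, then $h(M)\ge\sqrt k/10$ and $\lambda_0(M)\ge k/400$.
\end{theorem}

The inequalities between Poincar\'e and Sobolev hold or fail together.

\begin{corollary}\label{cor-sob}
Let $p\in[2,6)$. Then \eqref{sob} holds with a finite constant if and only if \eqref{cond} holds for some $R>0$. In that case, for an absolute constant $C$,
\[
C^{-1}\,\gamma(M)^{\frac12-\frac3p}\le C_p(M)\le C\,\gamma(M)^{\frac12-\frac3p}\,.
\]
\end{corollary}

Under a lower bound on the scalar curvature, the hyperbolic value of the entropy can be exceeded, but only by a few percent.

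\begin{theorem}\label{thm-ent}
If $\Scal\ge-6$ on $M$, then $\ent(M)\le\frac{\sqrt6+\sqrt{198}}{8}<2.066$.
\end{theorem}

\begin{theorem}\label{thm-ex}
For every $\delta\in(0,1)$ there is a complete smooth metric on $\R^3$ such that
\[
|\Sect+1|\le\delta\,,\qquad\Scal\ge-6\,,\qquad\liminf_{R\to\infty}\frac{\log|B_R(0)|}{R}>2\,.
\]
\end{theorem}

\subsection{Optimality and open points}

\noindent\emph{The constants}. We have not optimized the constants in \eqref{main}. The space $\mathbb H^2\times\R$ shows that the bounds in Theorem \ref{thm-mck} cannot be better than $\sqrt k$ and $k/4$. We do not know whether these values are the sharp ones.

\vspace{0.1cm}
\noindent\emph{Buser's inequality}. By \eqref{main}, $\lambda_0\le Ch^2$ with an absolute constant $C$. The classical reverse Cheeger inequality \cite{Bu} requires a lower Ricci bound.

\vspace{0.1cm}
\noindent\emph{The hypotheses}. The sign of the sectional curvatures cannot be dropped. The geometry $\mathrm{Sol}$ is simply connected with constant negative scalar curvature, and it has $\lambda_0=0$, being a unimodular solvable group. Our proof uses dimension three in an essential way, and we make no claim in higher dimensions.

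\vspace{0.1cm}
\noindent\emph{Closed manifolds}. Theorem \ref{thm-ent} applies to the universal cover of any closed nonpositively curved three-manifold with $\Scal\ge-6$. The metrics of Theorem \ref{thm-ex} do not arise in this way. They show that a positive answer to Lowe's question would have to use the compactness of the quotient.

\section{Geometric preliminaries}\label{sec-prel}

\subsection{Area element and scalar curvature}
Consider a three-dimensional metric $dr^2+g_r$, and denote $\partial_r$ by a prime. Let $J$ be the area element of the level surfaces, $\II$ their second fundamental form, $K$ their Gauss curvature, and $\kappa$ the ambient sectional curvature of their tangent planes. Put $H:=\operatorname{tr}\II$ and $\sigma:=\det\II$. Then
\[
J'=HJ\,,\qquad H'+H^2=2\sigma-\Ric(\partial_r,\partial_r)\,,\qquad K=\kappa+\sigma\,,\qquad -s=\kappa+\Ric(\partial_r,\partial_r)\,.
\]
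Combining these formulas, we get
\begin{equation}\label{key}
Q:=\frac{J''}{J}=2\sigma-\Ric(\partial_r,\partial_r)=s+K+\sigma\,.
\end{equation}

Now let $(r,\theta)\in(0,\infty)\times\Sph$ be polar coordinates about a point $o\in M$. We identify the geodesic sphere $S_r$ with $(\Sph,g_r)$ and write $dA_r=J(r,\theta)\,d\theta$. For $U\subset\Sph$ we put $|U|_r:=\int_UdA_r$. Since $\Sect\le0$, we have $\II>0$ and $-s\le\kappa\le0$. We will use the following consequences:
\begin{equation}\label{signs}
g_r\text{ is increasing in }r\,,\qquad J'\ge0\,,\qquad Q\ge0\,,\qquad -s\le K\le Q-s\,.
\end{equation}
In particular $J$ is convex in $r$, and the radial projection of $\{r\ge r_0\}$ onto $S_{r_0}$ is $1$-Lipschitz. Moreover, by \eqref{key} and Gauss-Bonnet, the function $A(r):=|S_r|$ satisfies
\begin{equation}\label{area}
A''(r)=4\pi+\int_{S_r}(s+\sigma)\,dA_r\,,\qquad A(0)=A'(0)=0\,.
\end{equation}

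\subsection{Inner parallel sets}
Let $U$ be an open subset, with smooth boundary, of a closed Riemannian surface $\Sigma$. For $t>0$ set $U^{t}:=\{x\in U:\dist(x,\Sigma\setminus U)>t\}$. We need the classical inequality of Fiala and Hartman \cite{F,H}; see also \cite[Chapter 4]{SST} and \cite[Chapter 1]{BZ}.

\begin{proposition}\label{prop-FH}
For almost every $t>0$, the set $U^t$ is bounded by finitely many disjoint, piecewise smooth, simple closed curves. Their total length $\ell(t)$ satisfies
\[
\ell(t)\le\operatorname{length}(\partial U)+\int_0^t\left(\int_{U^\tau}K\,dA-2\pi\chi(U^\tau)\right)d\tau\,,
\]
where $\chi$ is the Euler characteristic.
\end{proposition}

On geodesic spheres this has the following consequence.

\begin{lemma}\label{lem-par}
Let $U\subset S_r$ be open and bounded by $b\ge0$ disjoint smooth simple closed curves, of total length at most $L$. Put $B:=\int_UQ\,dA_r+2\pi b$. Then
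\begin{equation}\label{par}
\int_{U^1}s\,dA_r\le L+B\qquad\text{and}\qquad|U\setminus U^t|_r\le tL+\frac{t^2}{2}B\quad\forall t>0\,.
\end{equation}
\end{lemma}

\begin{proof}
Every component of $\Sph\setminus U^\tau$ contains a component of $\Sph\setminus U$. Hence, if $U^\tau\neq\emptyset$, there are at most $b$ of them, and for almost every such $\tau$ we have $\chi(U^\tau)=2-\chi(\Sph\setminus U^\tau)\ge2-b$. So in all cases $\chi(U^\tau)\ge-b$. Since $K\le Q-s$ and $Q\ge0$, Proposition \ref{prop-FH} yields
\[
\ell(t)+\int_0^t\int_{U^\tau}s\,dA_r\,d\tau\le L+tB\qquad\text{for a.e.\ }t>0\,.
\]
The inner integral is nonincreasing in $\tau$, so letting $t\to1$ gives the first inequality. The second follows from the coarea formula $|U\setminus U^t|_r=\int_0^t\ell$.
\end{proof}

\section{Proofs of the results on the spectral gap}\label{sec-gap}

\subsection{Removing short boundary curves}
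Lemma \ref{lem-par} is useful only if the number of boundary curves is controlled by their length. We can arrange this by passing to a smaller sphere.

\begin{lemma}\label{lem-fill}
Let $R>1$, and let $D\subset\Sph$ be open with smooth boundary of $g_R$-length $L$. Then there is an open set $U\subset\Sph$ whose boundary consists of at most $L/2$ of the components of $\partial D$, and such that
\[
|U\,\triangle\,D|_r\le L/4\qquad\forall r\in(0,R-1]\,.
\]
\end{lemma}

\begin{proof}
Let $c:[0,\ell]\to S_R$ be a component of $\partial D$ of length $\ell\le2$, parametrized by arclength. Consider the geodesic cone over $c$ with vertex $p=c(0)$,
\[
F(\tau,u):=\exp_p\big(\tau\exp_p^{-1}c(u)\big)\,,\qquad(\tau,u)\in[0,1]\times[0,\ell]\,.
\]
We have $|\partial_\tau F|\le\min\{u,\ell-u\}$. The norm of a Jacobi field is convex, so $|\partial_uF|\le\tau$. Therefore $F$ is a Lipschitz disc of area at most $\ell^2/8\le\ell/4$. It lies within distance $1$ of $p$, hence in $\{r\ge R-1\}$.

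Project this disc radially onto $S_{R-1}$, which does not increase its area. The image contains one of the two components of $\Sph\setminus c$. Indeed, if it missed a point in each, then $c$ would be contractible in the complement of two points that it separates. Call this component $E_c$. Then $|E_c|_r\le\ell/4$ for all $r\le R-1$.

Define $U$, up to the curves themselves, by $1_U\equiv1_D+\sum_c1_{E_c}\pmod2$, where $c$ ranges over the components of $\partial D$ of length at most $2$. The boundary of $U$ consists exactly of the remaining components, and there are at most $L/2$ of those. Finally, $|U\triangle D|_r\le\sum_c|E_c|_r\le L/4$.
\end{proof}

\subsection{The estimate on one slice}
The next lemma is the core of the proof. It bounds the area of a subset of a sphere by its boundary length and its total mean curvature.

\begin{lemma}\label{lem-slice}
Let $R>5$, and let $D\subset\Sph$ be open with smooth boundary of $g_R$-length $L$. Put $\eta:=\int_DH\,dA_R$.
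\begin{enumerate}
\item[(i)] If $s\ge1$ on $M$, then $|D|_R\le6.5\,\eta+7.35\,L$.
\item[(ii)] If $m:=m(1)>0$, then $|D|_R\le11.5\,\eta+27.35\,L+\frac{8\pi}{m}\,(\eta+8.6\,L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be given by Lemma \ref{lem-fill}. On every sphere $S_r$ with $r\le R$, its boundary has length at most $L$.

\emph{Step 1: the radial part}. Since $J$ is convex in $r$ and $\eta=\int_DJ'(R,\theta)\,d\theta$, we have
\begin{equation}\label{shift}
|D|_{R-t}-|D|_{R-t'}\le(t'-t)\,\eta\qquad\text{for }0\le t\le t'\le5\,.
\end{equation}
The function $\alpha(t):=|U|_{R-t}$ is convex and nonincreasing, with $\alpha''(t)=\int_UQ\,dA_{R-t}$. By \eqref{shift} and Lemma \ref{lem-fill},
\begin{equation}\label{alpha}
\int_2^5\alpha''\,dt\le-\alpha'(2)\le\alpha(1)-\alpha(2)\le\eta+|U\setminus D|_{R-1}\le\eta+\frac L4\,.
\end{equation}
On $S_{R-t}$, the constant in Lemma \ref{lem-par} is at most $B(t):=\alpha''(t)+\pi L$. By \eqref{alpha} there is $t_*\in[4,5]$ such that
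\[
B_*:=B(t_*)\le\eta+\left(\pi+\tfrac14\right)L\le\eta+3.4\,L\,.
\]
Let $\dist_*$, $dA_*$ and $|\cdot|_*$ refer to the metric $g_{R-t_*}$, and let $W^\tau$ be the inner parallel sets of $U$ in this metric. Again by \eqref{shift} and Lemma \ref{lem-fill},
\begin{equation}\label{DU}
|D|_R\le5\eta+\frac L4+|U|_*\,.
\end{equation}

\emph{Step 2: proof of} (i). If $s\ge1$, Lemma \ref{lem-par} gives
\[
|U|_*\le|U\setminus W^1|_*+\int_{W^1}s\,dA_*\le2L+\tfrac32B_*\,,
\]
and (i) follows from \eqref{DU}.

\emph{Step 3: counting deep points}. Let $\theta_1,\dots,\theta_n$ be a maximal family of points of $W^3$ with mutual $\dist_*$-distances at least $2$. Let $x_i\in M$ be the point with polar coordinates $(R-3,\theta_i)$. A path of length less than $1$ issuing from $x_i$ stays in $\{R-4<r<R-2\}$, and its projection onto $S_{R-t_*}$ has length less than $1$. Hence
\[
B_1(x_i)\subset\{(r,\theta):\ R-4<r<R-2\,,\ \dist_*(\theta,\theta_i)<1\}\,.
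\]
These sets are disjoint, and they lie in $(R-4,R-2)\times W^1$.

For $t\in[2,4]$ we have $g_{R-t}\ge g_{R-t_*}$. So $W^1$ is contained in the inner parallel set $U^1$ computed on $S_{R-t}$. Since $\int_{B_1(x_i)}s\,dV\ge m/2$ for each $i$, Lemma \ref{lem-par} and \eqref{alpha} yield
\begin{equation}\label{count}
\frac{nm}2\le\int_2^4\int_{W^1}s\,dA_{R-t}\,dt\le\int_2^4\big(L+B(t)\big)\,dt\le\eta+8.6\,L\,.
\end{equation}

\emph{Step 4: proof of} (ii). Consider the truncated Voronoi cells
\[
C_i:=\{\theta:\ \dist_*(\theta,\theta_i)<2\,,\ \dist_*(\theta,\theta_i)\le\dist_*(\theta,\theta_j)\ \ \forall j\}\,.
\]
They cover $W^3$ by maximality, lie in $W^1$, and overlap in null sets. A minimizing geodesic from $\theta_i$ to a point of $C_i$ stays in $C_i$.

Use geodesic polar coordinates about $\theta_i$ on $S_{R-t_*}$. In each direction, the minimizing geodesic stays in $C_i$ up to some length $\varrho\le2$. Along it, the Jacobian $j$ satisfies $j(0)=0$, $\dot j(0)=1$ and $\ddot j=-Kj\le sj$, by \eqref{signs}. Thus $j(u)\le u\,(1+\int_0^\varrho sj)$ for $u\le\varrho$, and so $\int_0^\varrho j\le2+2\int_0^\varrho sj$. Integrating over the directions, we obtain $|C_i|_*\le4\pi+2\int_{C_i}s\,dA_*$.

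We sum over $i$ and apply Lemma \ref{lem-par} twice:
\[
|W^3|_*\le4\pi n+2(L+B_*)\,,\qquad|U\setminus W^3|_*\le3L+\tfrac92B_*\,.
\]
Hence $|U|_*\le5L+\frac{13}2B_*+4\pi n$. Together with \eqref{DU} and \eqref{count}, this gives (ii).
\end{proof}

\subsection{The lower bounds}
We now integrate Lemma \ref{lem-slice} over the radius.

\begin{proof}[Proof of Theorem \ref{thm-mck} and of the first inequality in \eqref{main}]
Let $\Omega\subset M$ be bounded and open, with smooth boundary and outer unit normal $\nu$. Choose the pole $o$ at distance greater than $5$ from $\Omega$, and put $\phi:=\langle\nabla r,\nu\rangle$ on $\partial\Omega$. By Sard's theorem, for almost every $R$ the slice $D_R:=\Omega\cap S_R$ has smooth boundary. Let $L(R)$ and $\eta(R)$ be the corresponding quantities in Lemma \ref{lem-slice}. By the coarea formula and the divergence theorem,
\begin{equation}\label{coarea}
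\int|D_R|_R\,dR=|\Omega|\,,\qquad\int L\,dR=\int_{\partial\Omega}\sqrt{1-\phi^2}\,,\qquad\int\eta\,dR=\int_\Omega\Delta r\,dV=\int_{\partial\Omega}\phi\,.
\end{equation}

If $s\ge1$, then \eqref{coarea} and Lemma \ref{lem-slice}(i) give
\[
|\Omega|\le\sqrt{6.5^2+7.35^2}\;|\partial\Omega|\le10\,|\partial\Omega|\,.
\]
Theorem \ref{thm-mck} follows by scaling and by Cheeger's inequality.

If $m(1)>0$, then \eqref{coarea} and Lemma \ref{lem-slice}(ii) give
\[
|\Omega|\le\left(39+\frac{242}{m(1)}\right)|\partial\Omega|\,,\qquad\text{whence}\qquad h(M)\ge\frac{\min\{m(1),1\}}{300}\,.
\]
The last bound is trivial if $m(1)=0$. Dividing the metric by $R^2$ replaces $h$ with $Rh$, and $m(1)$ with $m(R)/R$. Therefore $300\,h(M)\ge\min\{m(R)/R^2,1/R\}$ for every $R>0$.
\end{proof}

\subsection{The upper bounds}
A ball with small total curvature carries a test function with an almost Euclidean Rayleigh quotient.

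\begin{proof}[End of the proof of Theorem \ref{thm-main}]
The middle inequality in \eqref{main} is Cheeger's. For the last one, let $0<R<1/\gamma(M)$, where $1/0=\infty$. By \eqref{def-gamma} we have $m(R)<R$. So there is $o\in M$ with $\int_{B_R(o)}|\Scal|\,dV<R$.

On the spheres about $o$, Gauss-Bonnet gives $\int\sigma=4\pi-\int\kappa\le4\pi+\int s$. Hence \eqref{area} yields $A''\le8\pi+\int_{S_r}|\Scal|$, and therefore $A(r)\le4\pi r^2+rR$ for $r\le R$. Also $A(r)\ge4\pi r^2$, because $\Sect\le0$. The Lipschitz function $f:=(R-r)_+$ is an admissible test function by density, and it satisfies
\begin{equation}\label{test}
\|\nabla f\|_2^2=|B_R(o)|\le4.7\,R^3\,,\qquad\|f\|_2^2\ge4\pi\int_0^R(R-r)^2r^2\,dr=\frac{2\pi}{15}R^5\,.
\end{equation}
Thus $\lambda_0\le12/R^2$. Letting $R\uparrow1/\gamma(M)$, we get $2\sqrt{\lambda_0}\le7\gamma(M)$. Finally, $\gamma(M)>0$ exactly when \eqref{cond} holds for some $R$.
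\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sob}]
Put $\vartheta:=\frac3p-\frac12\in(0,1]$. The constant $C_6(M)$ is bounded by an absolute constant, because $M$ satisfies the Euclidean isoperimetric inequality \cite{Kl}. If $\gamma>0$, then H\"older's inequality and \eqref{main} give
\[
C_p\le C_2^{\vartheta}\,C_6^{1-\vartheta}\le C\gamma^{-\vartheta}\,.
\]
Conversely, the function in \eqref{test} is at least $R/2$ on $B_{R/2}(o)$, whose volume is at least $\pi R^3/6$. Hence $C_p\ge R^{\vartheta}/7$ for every $R<1/\gamma$. This gives the lower bound, and it shows that $C_p=\infty$ if $\gamma=0$.
\end{proof}

\section{Volume entropy under a lower bound on the scalar curvature}\label{sec-ent}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm-ent}]
We have $s\le3$. Hence $\Ric(\partial_r,\partial_r)=-s-\kappa\ge-3$, and Laplacian comparison gives
\[
0<H\le\sqrt6\,\coth\big(\sqrt{3/2}\;r\big)\,.
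\]
Since $\sigma\le H^2/4$ and $A'=\int_{S_r}H$, identity \eqref{area} yields
\[
A''\le4\pi+3A+\frac{\sqrt6}{4}\coth\big(\sqrt{3/2}\;r\big)\,A'\,.
\]
Recall that $A\ge4\pi r^2$. So the positive function $y:=A'/A$ satisfies
\[
y'\le3+o(1)+\left(\frac{\sqrt6}4+o(1)\right)y-y^2\qquad\text{as }r\to\infty\,.
\]
Therefore $\limsup_{r\to\infty}y$ is at most the positive root of $y^2-\frac{\sqrt6}4y-3$, which is $(\sqrt6+\sqrt{198})/8$. The same bound then holds for the exponential growth rate of $A$, and of $|B_r|$.
\end{proof}

\subsection{Failure of the hyperbolic bound}
We perturb the hyperbolic metric in horospherical coordinates, and consider
\begin{equation}\label{metric}
g_{u,v}:=dr^2+e^{2r+2u}\,dx^2+e^{2r+2v}\,dy^2\,,
\end{equation}
where $u,v$ are functions of $(r,x)$, periodic in $x$. Here
\[
H=2+u'+v'\,,\qquad\sigma=H-1+u'v'\,,\qquad K=-e^{-2r-2u}\,(v_{xx}+v_x^2-u_xv_x)\,.
\]
By \eqref{key}, $s=3+E$ with
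\begin{equation}\label{E}
E:=(u+v)''+3(u+v)'+u'^2+v'^2+u'v'-K\,.
\end{equation}
If $v=0$ and $u$ depends only on $x$, then \eqref{metric} is hyperbolic, as one sees by reparametrizing $x$. The next lemma builds a slab across which the horospheres gain area at order $\varepsilon^2$, while the scalar curvature changes only at order $\varepsilon^3$. We write $\langle\cdot\rangle$ for the mean over a period in $x$.

\begin{lemma}\label{lem-slab}
There are constants $P,c,C>0$ with the following property. For every small $\varepsilon>0$, with $T:=\log(1/\varepsilon)$, there are smooth functions $u,v$, $P$-periodic in $x$, such that:
\begin{enumerate}
\item[(i)] $u=v=0$ for $r\le0$, while $v=0$ and $u=u_\infty(x)$ for $r\ge T-1$;
\item[(ii)] $u$, $v$ and their derivatives up to order two are bounded by $C\varepsilon$, and $|E|\le C\varepsilon^3$;
\item[(iii)] $\Lambda:=\langle e^{u_\infty}\rangle\ge1+c\,\varepsilon^2$.
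\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: first order}. Dilating a bump function, we find $T_0>0$ and $\zeta\in C_c^\infty((0,T_0))$ such that
\[
I:=\int\big(2\zeta^2+\zeta'^2-\zeta''^2\big)\,dr>0\,.
\]
For $\xi>0$ set $Z:=e^{-r}\zeta$ and $Y:=\xi^{-2}e^{2r}(Z''+3Z')$. Integration by parts gives
\[
\xi^2\int Z'Y'\,dr=\int e^{2r}\big(3Z'^2-Z''^2\big)\,dr=\int\big(3(\zeta'-\zeta)^2-(\zeta''-2\zeta'+\zeta)^2\big)\,dr=I\,.
\]
On the other hand, $\int Y'^2\,dr$ is a constant multiple of $\xi^{-4}$. So we can fix $\xi$ so large that
\[
F:=\int(Z'-Y')\,Y'\,dr>0\,.
\]
Put $P:=2\pi/\xi$, $u_1:=(Z-Y)\cos\xi x$ and $v_1:=Y\cos\xi x$. These functions solve the linearization of $E=0$, namely
\[
(u_1+v_1)''+3(u_1+v_1)'+e^{-2r}\,\partial_x^2v_1=0\,.
\]

\emph{Step 2: second order}. We take $u:=\varepsilon u_1+\varepsilon^2u_2$ and $v:=\varepsilon v_1$. The coefficient of $\varepsilon^2$ in \eqref{E} is then $u_2''+3u_2'+\Gamma$. Here $\Gamma(r,x)$ depends only on $u_1,v_1$, and it is smooth, periodic in $x$, and supported in $\{0<r<T_0\}$. Fix a smooth function $\omega$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$, and define
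\[
\psi(r,x):=-\int_0^re^{-3(r-\rho)}\,\Gamma(\rho,x)\,d\rho\,,\qquad u_2(r,x):=\int_0^r\omega(\rho-T)\,\psi(\rho,x)\,d\rho\,.
\]
For small $\varepsilon$ we have $T>T_0+2$, and (i) holds. The function $\psi$ and its derivatives are $O(e^{-3r})$, so $u_2$ and its derivatives are bounded uniformly in $T$.

For $r\le T_0$ the coefficients of $\varepsilon$ and $\varepsilon^2$ in \eqref{E} vanish, so $E=O(\varepsilon^3)$. For $r\ge T_0$ we have $v=0$ and $K=0$, and hence
\[
E=\varepsilon^2\,\omega'(r-T)\,\psi+\varepsilon^4u_2'^2=O(\varepsilon^4)\,.
\]
This proves (ii).

\emph{Step 3: the gain in area}. Let $a(r):=\langle J\rangle$, where $J=e^{2r+u+v}$. Since $KJ=-(e^{v-u}v_x)_x$ has zero mean, \eqref{key} gives
\[
a''=\big\langle(s+\sigma)J\big\rangle=2a+a'+\big\langle(E+u'v')J\big\rangle\,,
\]
that is,
\[
\big(e^{-2r}(a'+a)\big)'=\big\langle(E+u'v')\,e^{u+v}\big\rangle\,.
\]
The function $e^{-2r}(a'+a)$ equals $3$ at $r=0$ and $3\Lambda$ at $r=T$. Therefore
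\[
3(\Lambda-1)=\tfrac12F\varepsilon^2+O(T\varepsilon^3)\,.
\]
Since $T\varepsilon\to0$ as $\varepsilon\to0$, this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
We stack infinitely many copies of the slab. On $\R^3$, with coordinates $(r,x,y)$, define for $j\ge0$
\[
r_j:=r-jT\,,\qquad y_j:=e^{jT}y\,,\qquad x_0:=x\,,\qquad x_{j+1}:=e^T\int_0^{x_j}e^{u_\infty(z)}\,dz\,.
\]
Let $g:=g_{0,0}$ on $\{r\le0\}$. On $\{jT\le r\le(j+1)T\}$, let $g$ be the metric $g_{u,v}$ written in the coordinates $(r_j,x_j,y_j)$. By Lemma \ref{lem-slab}(i), just below $\{r=(j+1)T\}$ this metric equals $dr_{j+1}^2+e^{2r_{j+1}}(dx_{j+1}^2+dy_{j+1}^2)$. So $g$ is smooth. It is complete, because $|\nabla r|=1$ and $g$ is uniformly equivalent to $g_{0,0}$ on each half-space $\{r\le\text{const}\}$. By Lemma \ref{lem-slab}(ii),
\begin{equation}\label{curv}
\Sect=-1+O(\varepsilon)\,,\qquad\Scal\ge-6-2C\varepsilon^3\,.
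\end{equation}

Put $\mu:=e^T\Lambda\ge2$. The map $x_j\mapsto x_{j+1}$ is increasing and sends every interval of length $P$ to one of length $\mu P$. Let $\ell_j$ be the length of the interval $\{0\le x\le3P\}$ in the coordinate $x_j$. Then $\ell_{j+1}\ge\mu(\ell_j-P)$, so that $\ell_{j+1}-2P\ge\mu(\ell_j-2P)$. It follows that $\ell_j\ge\mu^jP$.

Consequently, the box $[jT,(j+1)T]\times[0,3P]\times[0,1]$ has volume at least $\frac12P\mu^je^{jT}$. The $r$-lines have unit speed, so this box lies within distance $(j+1)T+C'$ of the origin, with $C'$ independent of $j$. Hence
\[
\liminf_{R\to\infty}\frac{\log|B_R(0)|}{R}\ge\frac{\log\mu+T}{T}\ge2+\frac{\log(1+c\varepsilon^2)}{\log(1/\varepsilon)}\,.
\]
Finally, multiply $g$ by $1+C\varepsilon^3/3$. By \eqref{curv}, the new metric has $\Scal\ge-6$, and $|\Sect+1|\le\delta$ if $\varepsilon$ is small. Its growth rate is that of $g$ divided by $1+O(\varepsilon^3)$. Since $\varepsilon^3=o\big(\varepsilon^2/\log(1/\varepsilon)\big)$, this rate is still greater than $2$ for small $\varepsilon$.
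\end{proof}

\end{document}
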